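\documentclass[10pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{crit*}{Criterion}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\fhi}{\varphi}
\newcommand{\se}{\subseteq}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\hb}{\mathrm{H}_\mathrm{b}}
\newcommand{\cat}{{\upshape CAT(0)}}

\begin{document}
\title{Topological amenability and CAT(0) complexes of dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a group acting on a two-dimensional CAT(0) complex with finitely many shapes is exact if and only if its vertex stabilisers are exact. In particular, groups acting properly on such complexes, non-positively curved triangles of exact groups and all two-dimensional Artin groups admit amenable actions on compact spaces.
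\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
An action of a discrete group on a compact space is topologically amenable precisely when bounded cohomology vanishes on a suitable class of dual modules. This was shown by Monod~\cite{Monod} and by Brodzki--Niblo--Nowak--Wright~\cite{BNNW}. The groups admitting such an action are the \emph{exact} groups~\cite{Anantharaman,Ozawa00}. Not every group is exact~\cite{Gromov,Osajda}, and one would like to know which geometric conditions force exactness. A basic case is non-positive curvature: is every \cat\ group exact?

\medskip

The known positive answers use more than the \cat\ inequality. They concern trees~\cite{Dykema,Tu}, hyperbolic spaces~\cite{Adams,Ozawa06}, cube complexes~\cite{BCGNW,Campbell-Niblo,Guentner-Niblo} and buildings~\cite{Lecureux}. To our knowledge, the question has remained open even for polygonal complexes. The closest results are those of Hoda--Osajda~\cite{Hoda-Osajda} on two-dimensional systolic complexes, where the triangles are equilateral, and of Horbez--Huang~\cite{Horbez-Huang} on CAT($-1$) complexes, which cover the two-dimensional Artin groups of hyperbolic type.

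\medskip

We settle the polygonal case, with arbitrary angles and without assuming that the action is proper. The question in higher dimensions is not answered here; see Remark~\ref{rem:higher}.

\subsection{Complexes of dimension two}
By a \emph{\cat\ polygonal complex} we mean a Euclidean cell complex of dimension at most two whose path metric is \cat. It has \emph{finitely many shapes} if its cells fall into finitely many isometry types, as they do when a group acts cocompactly. It need not be locally finite. All actions are by cellular isometries.

\medskip

It is tempting to let the group act on the visual boundary, but this fails already for $F_2\times\mathbf Z$ acting on the product of a tree and a line: the two vertical directions are fixed. A sequence of vertices converging to such a direction does, however, know more than its limit. The geodesics towards these vertices are only \emph{almost} vertical, and they leave each vertical line on a definite side. We shall keep track of this side and show that nothing more is needed.

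\begin{thm*}[Concise version]
Let $G$ be a group acting on a \cat\ polygonal complex with finitely many shapes. Then $G$ is exact if and only if all vertex stabilisers are exact.
\end{thm*}

Two comments lead to a more precise statement.

\medskip

a.~The compact space that we use is the \v{C}ech--Stone compactification $\beta V$ of the vertex set. The geometric content of the theorem is that each of its points determines almost invariant probabilities on $V$. This requires no hypothesis on the stabilisers.

\medskip

b.~When the stabilisers are amenable, for instance when the action is proper, the space $\beta V$ is itself amenable. The criterion of~\cite{Monod} then turns the theorem into a vanishing statement.

\begin{thm*}[Long version]
Let $G$ be a countable group acting on a countable simplicial \cat\ polygonal complex $X$ with finitely many shapes, and let $V$ be the set of vertices.
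\begin{enumerate}
\item There are Borel maps $\mu_{k,n}\colon\beta V\to\Prob(V)$ such that\label{pt:maps}
$$\lim_{k\to\infty}\ \limsup_{n\to\infty}\ \big\|g\mu_{k,n}(\omega)-\mu_{k,n}(g\omega)\big\|_1\ =\ 0\kern8mm(\forall\,g\in G,\ \omega\in\beta V).$$
\item If the vertex stabilisers are exact, then the $G$-action on $\beta V\times\beta G$ is topologically amenable.\label{pt:exact}
\item If the vertex stabilisers are amenable, then the $G$-action on $\beta V$ is topologically amenable. Hence $\hb^n(G,E^*)=0$ for all $n\geq1$ and all $(G,\beta V)$-modules $E$ of type~{\upshape M} in the sense of~\cite{Monod}.\label{pt:amen}
\end{enumerate}
\end{thm*}

\noindent
All the work goes into~\eqref{pt:maps}. Several ingredients are borrowed. The transverse space of a point at infinity is taken from Leeb~\cite{Leeb}, and the idea of refining the boundary with it in order to obtain amenability appears in work of Caprace~\cite{Caprace} and L\'ecureux~\cite{Lecureux}. The passage from~\eqref{pt:maps} to the other points is a criterion of Ozawa~\cite{Ozawa06}, used for complexes in~\cite{Guentner-Niblo,Horbez-Huang}. The finiteness properties of complexes that we need are due to Bridson.

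\section{Context}
In this section, $X$ is a simplicial \cat\ polygonal complex with finitely many shapes, not reduced to a point. It is not assumed countable. Our reference for \cat\ geometry is~\cite{BH}.

\subsection{Complexes}\label{sec:complexes}
We shall use the following standard facts from~\cite[I.7 and II.5]{BH}.

\begin{enumerate}
\item[(a)] The space $X$ is complete. Subcomplexes are closed, closed simplices are convex, and open triangles are open in $X$.
\item[(b)] The link $\Lk(v)$ of a vertex is a metric graph without cycles shorter than $2\pi$, and near $v$ the space $X$ is the Euclidean cone over $\Lk(v)$. At an interior point of an edge $e$, the space of directions consists of the two directions along $e$, joined by one arc of length $\pi$ for each triangle containing $e$.
\item[(c)] For every $R$, the number of open simplices met by a geodesic of length at most $R$ is bounded. Consequently, \emph{the distances between closed simplices take only finitely many values in $[0,R]$}.
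\item[(d)] Barycentric coordinates define a $C$-Lipschitz map $\kappa\colon X\to\Prob(V)\se\ell^1V$ for some $C$.
\end{enumerate}

For the second part of~(c), note that such a distance can be computed within a connected subcomplex having a bounded number of simplices, and that there are finitely many isometry types of those. We denote by $w$ the least positive distance between two closed simplices.

\subsection{Gates}
An edge $e$ containing the vertex $v$ is also viewed as a vertex of $\Lk(v)$, and a triangle containing $v$ as an edge of $\Lk(v)$.

\begin{lem}\label{lem:gate}
Let $\zeta$ be a vertex of $X$ or a point of the visual boundary $\partial X$. Denote by $\gamma_x$ the geodesic from $x$ to $\zeta$ and let $e$ be an edge.
\begin{enumerate}
\item Either $\gamma_x$ starts along $e$ for every interior point $x$ of $e$, or there is a single triangle in whose interior all these $\gamma_x$ start. We call this triangle the \emph{gate} of $e$ towards $\zeta$.\label{pt:gate}
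\item Let $v\neq\zeta$ be an endpoint of $e$ and let $\theta\in\Lk(v)$ be the direction of $\gamma_v$. Then $e$ has a gate if and only if $0<d(e,\theta)<\pi$. In that case, the gate is the edge of $\Lk(v)$ along which the geodesic from $e$ to $\theta$ starts.\label{pt:link}
\end{enumerate}
\end{lem}

\begin{proof}
If one $\gamma_x$ starts along $e$, then it follows $e$ up to an endpoint, since by~(b) it cannot turn at an interior point. The others are obtained by shortening or prolonging it. Otherwise, each $\gamma_x$ starts in the interior of some triangle. That triangle is locally constant in $x$ by~(a), because $\gamma_x(t)$ depends continuously on $x$. This proves~\eqref{pt:gate}.

If $\theta=e$, then $\gamma_v$ contains $e$. If $d(e,\theta)\geq\pi$, then $e$ followed by $\gamma_v$ is a geodesic. In both cases there is no gate. Suppose now $0<d(e,\theta)<\pi$, fix a small $t>0$ and let $x\in e$ tend to $v$. The direction $\theta_x$ from $v$ to $\gamma_x(t)$ tends to $\theta$. The segment from $x$ to $\gamma_x(t)$ lies in the Euclidean sector over the geodesic from $e$ to $\theta_x$ in $\Lk(v)$. For $x$ close to $v$, that geodesic starts along the same edge as the geodesic from $e$ to $\theta$.
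\end{proof}

\subsection{The transverse tree}
Call a geodesic ray \emph{singular} if it starts at a vertex and is contained in the $1$-skeleton.

\begin{lem}\label{lem:spine}
For every $\eta>0$ there is $0<\delta\leq\eta$ such that any ray staying at distance $<\delta$ from the $1$-skeleton has a subray within Hausdorff distance $\eta$ of a singular ray.
\end{lem}

\begin{proof}
We may decrease $\eta$. By~(c), we can thus assume that $4\eta<w$ and that the number
\begin{equation}\label{eq:defect}
d(u,v)+d(v,u')-d(u,u'),
\end{equation}
where $u,u'$ are vertices adjacent to a vertex $v$, is either zero or larger than $6\eta$. If a point $x$ is within $\delta$ of two distinct edges, then $\kappa(x)$ gives mass at least $1-2C\delta$ to their intersection. We can therefore choose $\delta\leq\eta$ so that any such point is at distance $<\eta$ from a vertex.

Let $r$ be a ray as in the statement. The closed $\eta$-balls around the vertices are convex and uniformly separated, and $r$ meets each of them in an interval. Outside these balls, the open $\delta$-neighbourhoods of the edges are pairwise disjoint. Hence $r$ stays close to a single edge between two successive balls. In particular it meets infinitely many balls; let $v_1,v_2,\ldots$ be their centres, in order. The vertices $v_i\neq v_{i+1}$ are within $2\eta<w$ of the edge followed by $r$ between them, so they are its two endpoints.

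Since $r$ passes within $\eta$ of $v_{i-1},v_i,v_{i+1}$ in this order, the quantity~\eqref{eq:defect} for this triple is at most $6\eta$, hence zero. Thus the edges $[v_i,v_{i+1}]$ form a local geodesic, and therefore a singular ray. It is within $\eta$ of a subray of $r$ by convexity of the metric.
\end{proof}

Fix $\xi\in\partial X$. For rays $r,r'$ ending at $\xi$, the \emph{transverse distance} is
$$d_\xi(r,r')\ =\ \inf_{t,t'}d\big(r(t),r'(t')\big)\ =\ \lim_{t\to\infty}d\big(r(t),r'\big).$$
This is a pseudo-metric. The completion $T_\xi$ of the associated metric space is a \cat\ space~\cite[Prop.~2.8]{Leeb}. We write $[r]\in T_\xi$ for the class of $r$, and $S_\xi\se T_\xi$ for the (possibly empty) set of classes of singular rays.

\begin{prop}\label{prop:tree}
\leavevmode
\begin{enumerate}
\item Two singular rays ending at $\xi$ either share a subray, or have subrays forming the sides of a flat half-strip. In the second case, the width of the strip is their transverse distance and is at least $w$.\label{pt:strip}
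\item $T_\xi$ is a real tree and all its branch points belong to $S_\xi$.\label{pt:tree}
\end{enumerate}
\end{prop}

\begin{proof}
Let $\rho,\rho'$ be the two rays. The function $t\mapsto d(\rho(t),\rho')$ is convex and bounded, hence non-increasing. Whenever $\rho(t)$ is a vertex, its value is a distance between two closed simplices. By~(c) the function is eventually constant, with value $0$ or at least $w$. In the first case the rays share a subray. In the second, any two far points of $\rho$ and their projections to $\rho'$ form a quadrilateral all of whose angles are at least $\pi/2$. It bounds a flat rectangle~\cite[II.2.11]{BH}, and~\eqref{pt:strip} follows.

In particular $S_\xi$ is closed and discrete. We claim that every $y\notin S_\xi$ has a neighbourhood isometric to an interval. Choose $\eta$ such that $S_\xi$ avoids the ball of radius $2\eta$ around $y$, let $\delta$ be given by Lemma~\ref{lem:spine}, and let $r$ be a ray with $d([r],y)<\delta/8$. By that lemma, there are times $t_n\to\infty$ at which $r$ is at distance at least $\delta$ from the $1$-skeleton. The open ball of radius $\delta$ around $r(t_n)$ is then a Euclidean disc.

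Consider finitely many rays $r_i$ with $d_\xi(r_i,r)<\delta/4$. For large $n$, each $r_i$ crosses the disc along a chord passing within $\delta/4$ of the centre. If a point of $r_i$ is within $\delta/3$ of the centre, then its projection to $r_j$ still lies in the disc. Identify all the discs and pass to a subsequence along which the chords converge to lines $L_i$ in the plane. The distance to $L_j$ is constant, equal to $d_\xi(r_i,r_j)$, along a segment of $L_i$. Thus these lines are parallel and the points $[r_i]$ embed isometrically into $\mathbf R$. By density, the same holds for all finite subsets of the open ball of radius $\delta/4$ around $[r]$. This ball is convex, so it is an interval, and the claim is proved.

Suppose that $T_\xi$ contains an embedded circle. By the claim, the circle contains an open interval $U$ which is open in $T_\xi$. Collapsing the complement of $U$ gives a map from $T_\xi$ to a circle that is not null-homotopic, although $T_\xi$ is contractible. Thus there is no embedded circle and $T_\xi$ is a real tree. By the claim again, it does not branch outside $S_\xi$.
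\end{proof}

Rays give probabilities on $V$ through the averages
$$A_n(r)\ =\ \frac1n\int_0^n\kappa(r(t))\,dt.$$
If $r,r'$ end at $\xi$, then $d(r(t+s),r'(t'+s))$ is non-increasing in $s$ for all $t,t'$. Therefore~(d) implies
\begin{equation}\label{eq:average}
\limsup_{n\to\infty}\ \big\|A_n(r)-A_n(r')\big\|_1\ \leq\ C\,d_\xi(r,r').
\end{equation}

\subsection{Ultrapowers}\label{sec:ultra}
Let $\omega\in\beta V$ be an ultrafilter. A property holds for \emph{most} vertices $o$ if it holds on a set belonging to $\omega$. Let $X_\omega$ be the metric ultrapower of $X$ along $\omega$. It is a complete \cat\ space containing $X$ as a closed convex subset.

It is also a simplicial complex with the same shapes as $X$. Its simplices are the limits of bounded families of simplices of $X$. They meet along faces by~(d), and the limit metric is the path metric by~(c). Thus $X$ is a subcomplex of $X_\omega$, and Lemma~\ref{lem:gate} applies to $X_\omega$.

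For $x\in X$, the segments $[x,o]$ converge along $\omega$ to a geodesic $\gamma^\omega_x$ of $X_\omega$. All these geodesics end at the same point $\zeta_\omega$, which is either a vertex of $X_\omega$ or a point of $\partial X_\omega$. If one of them is a ray contained in $X$, then $\zeta_\omega\in\partial X$ and they all are.

\section{Amenability at infinity}
Recall that an action of $G$ on a compact space $\Omega$ is \emph{topologically amenable} when there is a net of continuous maps $\Omega\to\Prob(G)$ that are asymptotically equivariant, uniformly on $\Omega$, for the $\ell^1$-norm. The following is~\cite[Prop.~11]{Ozawa06}.

\begin{crit*}[Ozawa]
Let $G$ be a countable group, $\Omega$ and $Y$ compact $G$-spaces, and $V$ a countable $G$-set. Suppose that there is a net of Borel maps $\mu_j\colon\Omega\to\Prob(V)$ such that
$$\lim_j\int_\Omega\big\|g\mu_j(\omega)-\mu_j(g\omega)\big\|_1\,dm(\omega)\ =\ 0$$
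for every $g\in G$ and every Radon probability measure $m$ on $\Omega$. If the stabiliser of each point of $V$ acts amenably on $Y$, then $G$ acts amenably on $\Omega\times Y$.
\end{crit*}

Most of our almost invariant probabilities will come from the following device.

\begin{defn}
A \emph{descent} on a non-empty set is a self-map $\fhi$ such that the graph with edges $\{c,\fhi(c)\}$ is connected.
\end{defn}

For a descent, write $\nu_k(c)=\frac1k\sum_{i<k}\delta_{\fhi^i(c)}$. Since $\|\nu_k(c)-\nu_k(\fhi(c))\|_1\leq2/k$, we have
\begin{equation}\label{eq:descent}
\lim_{k\to\infty}\big\|\nu_k(c)-\nu_k(c')\big\|_1\ =\ 0\kern8mm(\forall\,c,c').
\end{equation}

\subsection{Proofs}
Let $G$ and $X$ be as in the long version of the theorem. We may assume that $X$ is not a point. Fix $\omega\in\beta V$ and write $\zeta=\zeta_\omega$ and $\gamma_x=\gamma_x^\omega$. We first attach a descent to $\omega$ in two cases. These constructions involve no choices, so any $g\in G$ carries the objects attached to $\omega$ to those attached to $g\omega$.

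\medskip

\emph{First case: $\zeta\notin\partial X$.}
If $\zeta$ is not a vertex of $X$, this means that the limiting geodesics leave $X$; that can happen only if $X$ is not locally finite. In any event, for $x\in X$ the intersection $\gamma_x\cap X$ is a compact segment $[x,p(x)]$. Define
$$N\ =\ p(X)\ =\ \{x\in X: p(x)=x\}.$$

\begin{prop}\label{prop:N}
$N$ is a connected subcomplex of the $1$-skeleton of $X$, and $\omega$ determines a descent on its set of vertices.
\end{prop}

\begin{proof}
If $\zeta\in X$, then $N=\{\zeta\}$ and there is nothing to prove. Assume $\zeta\notin X$.

Open triangles of $X$ are open in $X_\omega$ and hence do not meet $N$. An interior point of an edge $e$ of $X$ belongs to $N$ if and only if $e$ has a gate towards $\zeta$ in $X_\omega$ and this gate is not a triangle of $X$. Then the whole interior of $e$ lies in $N$. We check that so does an endpoint $v$ of $e$. Otherwise, the direction $\theta$ of $\gamma_v$ lies in the link of $v$ in $X$. By Lemma~\ref{lem:gate}\eqref{pt:link}, the gate of $e$ is determined by the geodesic from $e$ to $\theta$, which has length $<\pi$. This geodesic lies in the link of $v$ in $X$ because $X$ is convex. The gate is therefore a triangle of $X$, a contradiction. Thus $N$ is a subcomplex, and in particular it is closed.

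Next, $p$ is continuous. Indeed, write $p(x)=\gamma_x(\ell(x))$ and let $x_n\to x$. Then $\gamma_{x_n}\to\gamma_x$ locally uniformly. Since $X$ is closed in $X_\omega$, we have $\limsup\ell(x_n)\leq\ell(x)$. If $\ell'$ is an accumulation point of $\ell(x_n)$, then $\gamma_x(\ell')\in N$ because $N$ is closed, and so $\ell'=\ell(x)$. It follows that $N=p(X)$ is connected.

Say that an edge $e$ \emph{descends from} its endpoint $v$ if, for most $o$, the segment $[v,o]$ is non-trivial and makes an angle $<\pi/2$ with $e$. A triangle in a \cat\ space cannot have two angles $\geq\pi/2$. Hence every edge descends from at least one of its endpoints.

We claim that at most one edge of $N$ descends from a given vertex $v$. Suppose that two distinct edges $e,e'$ of $X$ descend from $v$. For most $o$, the direction $\theta_o$ of $[v,o]$ is at distance $<\pi/2$ from both $e$ and $e'$ in $\Lk(v)$. As there are no cycles shorter than $2\pi$, the three points span a tripod, which contains the unique geodesic $[e,e']$. The centre of the tripod differs from $e$ or from $e'$; say that it differs from $e$ for most $o$. Then $[e,\theta_o]$ starts along the first edge of $[e,e']$. By Lemma~\ref{lem:gate}\eqref{pt:link}, the gate of $e$ towards most $o$ is therefore one fixed triangle $\Delta$ of $X$. For $x$ in the interior of $e$, the segments $[x,o]$ remain in $\Delta$ for a time bounded below independently of $o$. Thus $\gamma_x$ starts in $\Delta\se X$ and $e$ is not an edge of $N$. This proves the claim.

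Let $\fhi(v)$ be the other endpoint of the edge of $N$ descending from $v$, and set $\fhi(v)=v$ if there is no such edge. Every edge of $N$ has the form $\{v,\fhi(v)\}$, so $\fhi$ is a descent.
\end{proof}

\emph{Second case: $\zeta=\xi\in\partial X$ and $S_\xi\neq\varnothing$.}
Here the point $\xi$ alone is not enough, and we use the gates towards the vertices $o$ themselves.

\begin{prop}\label{prop:S}
The ultrafilter $\omega$ determines a descent on $S_\xi$.
\end{prop}

\begin{proof}
Call two distinct points of $S_\xi$ \emph{neighbours} if the segment between them in $T_\xi$ contains no other point of $S_\xi$. Since $S_\xi$ is uniformly discrete, the neighbour graph is connected.

Let $c,c'$ be neighbours, represented by singular rays $\rho,\rho'$ which form the sides of a flat half-strip $\Sigma$ beyond some point. Let $e$ be an edge of $\rho$ contained in $\Sigma$. By~(b), near the midpoint of $e$ the strip coincides with one triangle $\Delta(e,c')$ containing $e$. Say that $e$ \emph{points towards} $c'$ if $\Delta(e,c')$ is the gate of $e$ towards most $o$. Say that $c$ points towards $c'$ if all but finitely many edges of $\rho$ do. This does not depend on the choice of $\rho$ and $\rho'$, by Proposition~\ref{prop:tree}\eqref{pt:strip}.

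\smallskip
\emph{A class points towards at most one neighbour.} Let $c'\neq c''$ be neighbours of $c$. By Proposition~\ref{prop:tree}\eqref{pt:tree}, the point $c$ lies between $c'$ and $c''$. Consider the midpoint of a far edge $e$ of $\rho$, and the two segments issuing from it that cross the two strips orthogonally. Their far endpoints are at distance at least $d(c',c'')=d(c',c)+d(c,c'')$, which is the sum of their lengths. The two segments are therefore opposite, and $\Delta(e,c')\neq\Delta(e,c'')$. So $e$ cannot point towards both.

\smallskip
\emph{Of two neighbours, at least one points towards the other.} It suffices to show the following: if $e\se\rho$ and $e'\se\rho'$ are edges contained in $\Sigma$, then $e$ points towards $c'$ or $e'$ points towards $c$. Suppose that neither does, and let $m,m'$ be their midpoints. The segment $[m,m']\se\Sigma$ makes an angle $\vartheta\in(0,\pi)$ with the forward direction of $\rho$ at $m$. It makes the angle $\pi-\vartheta$ with the forward direction of $\rho'$ at $m'$.

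Let $\alpha_o$ be the angle between $[m,o]$ and the forward direction of $\rho$. The segments $[m,o]$ converge along $\omega$ to the ray from $m$ to $\xi$, which is a subray of $\rho$. Thus $\alpha_o\to0$. For most $o$, the segment $[m,o]$ starts along $e$ or in a triangle other than $\Delta(e,c')$. By~(b) we deduce that, for most $o$,
$$\angle_m(o,m')\ =\ \vartheta+\alpha_o\ \geq\ \vartheta,\kern8mm\text{and likewise}\kern8mm\angle_{m'}(o,m)\ \geq\ \pi-\vartheta.$$
The Euclidean comparison triangle of $(m,m',o)$ then has two positive angles whose sum is at least $\pi$. This is impossible, even for a degenerate triangle.

\smallskip
Let $\fhi(c)$ be the neighbour towards which $c$ points, and set $\fhi(c)=c$ if there is none. Every pair of neighbours has the form $\{c,\fhi(c)\}$, so $\fhi$ is a descent.
\end{proof}

\emph{Third case: $\zeta=\xi\in\partial X$ and $S_\xi=\varnothing$.}
By Proposition~\ref{prop:tree}\eqref{pt:tree}, the space $T_\xi$ is isometric to a closed interval of $\mathbf R$, bounded or not. For $y\in T_\xi$, let $\nu_k(y)$ be the normalised length measure on the ball of radius $k$ around $y$, or the point mass if $T_\xi$ is a point. These measures again satisfy~\eqref{eq:descent}, for the total variation norm.

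\medskip

\emph{Proof of~\eqref{pt:maps}.}
Enumerate $V$, and choose a dense sequence $x_1,x_2,\ldots$ in $X$. Define a base point $c(\omega)$ as follows. In the first case, it is the first vertex of $N$. In the second case, it is $[\gamma_v]$ for the first vertex $v$ such that $\gamma_v$ is singular. In the third case, it is $[\gamma_{x_1}]$. Let $\nu_k^\omega=\nu_k(c(\omega))$. The base point is the only choice that we have made, so~\eqref{eq:descent} gives
\begin{equation}\label{eq:nu}
\lim_{k\to\infty}\big\|g\nu_k^\omega-\nu_k^{g\omega}\big\|\ =\ 0\kern8mm(\forall\,g\in G,\ \omega\in\beta V).
\end{equation}
In the first case, $\nu_k^\omega$ is a probability on $V$ and we simply set $\mu_{k,n}(\omega)=\nu_k^\omega$.

In the other two cases, $\nu_k^\omega$ lives on $T_\xi$. The map $x\mapsto[\gamma_x]$ is $1$-Lipschitz and has dense image. For $y\in T_\xi$, we can therefore let $r_k^\omega(y)$ be the first of the rays $\gamma_{x_j}$ whose class is at distance $<1/k$ from $y$. Set
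$$\mu_{k,n}(\omega)\ =\ \int_{T_\xi}A_n\big(r_k^\omega(y)\big)\,d\nu_k^\omega(y).$$
The rays $g\,r_k^\omega(y)$ and $r_k^{g\omega}(gy)$ both end at $g\xi$, and their transverse distance is less than $2/k$. By~\eqref{eq:average} and Fatou's lemma,
$$\limsup_{n\to\infty}\ \big\|g\mu_{k,n}(\omega)-\mu_{k,n}(g\omega)\big\|_1\ \leq\ \big\|g\nu_k^\omega-\nu_k^{g\omega}\big\|+\frac{2C}{k}.$$
This tends to zero as $k\to\infty$ by~\eqref{eq:nu}.

It remains to check that the maps $\mu_{k,n}$ are Borel. Extend finite geodesics as constants beyond their endpoint. For $x\in X$, $t\geq0$ and $v\in V$, the $v$-th barycentric coordinate of $\gamma_x^\omega(t)$ is a continuous function of $\omega$. The point $\gamma_x^\omega(t)$ lies in $X$ exactly when these coordinates add up to one, and it is then determined by them. Hence the following depend on $\omega$ in a Borel way:
\begin{itemize}
\item the distinction between the three cases, and the subcomplex $N$;
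\item the set of vertices $v$ for which $\gamma_v$ is singular, and the edges of these rays;
\item the transverse distances among the rays $\gamma_v$ and $\gamma_{x_j}$, and thus the neighbour relation;
\item the triangles $\Delta(e,c')$, since for far edges $e$ they contain the beginning of the shortest segment from the midpoint of $e$ to a singular ray representing $c'$;
\item the averages $A_n(\gamma_{x_j})$.
\end{itemize}
The conditions ``$e$ descends from $v$'' and ``$\Delta$ is the gate of $e$ towards most $o$'' define clopen subsets of $\beta V$. Both descents are obtained from these data by countably many operations. In the third case, the $\nu_k^\omega$-measure of $\{y:r_k^\omega(y)=\gamma_{x_j}\}$ is a Borel function of the transverse distances among the rays $\gamma_{x_i}$. This proves~\eqref{pt:maps}.

\medskip

\eqref{pt:maps}$\Rightarrow$\eqref{pt:exact} and \eqref{pt:maps}$\Rightarrow$\eqref{pt:amen}.
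Take finitely many elements $g\in G$, finitely many Radon probability measures $m$ on $\beta V$ and $\epsilon>0$. By dominated convergence and Fatou's lemma, we can choose first $k$ and then $n$ so that
$$\int_{\beta V}\big\|g\mu_{k,n}(\omega)-\mu_{k,n}(g\omega)\big\|_1\,dm(\omega)\ <\ \epsilon$$
for all these $g$ and $m$. This provides the net required by Ozawa's criterion.

An exact subgroup $H<G$ acts amenably on $\beta H$, and hence on $\beta G$, which maps $H$-equivariantly to $\beta H$. We obtain~\eqref{pt:exact} with $Y=\beta G$. We obtain the amenability in~\eqref{pt:amen} by taking for $Y$ a point. The vanishing in~\eqref{pt:amen} is then the main result of~\cite{Monod}.

\medskip

\emph{The concise version.}
Exactness passes to subgroups, to extensions, to overgroups of finite index and to directed unions~\cite{Kirchberg-Wassermann}. This gives one implication, and for the other it allows us to assume that $G$ is countable. After two barycentric subdivisions, the complex is simplicial. The new vertex stabilisers are still exact, since each has a finite index subgroup fixing an old vertex.

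Finally, $G$ preserves a countable convex subcomplex. To see this, start with the orbit of a vertex. Repeatedly add the closures of all open simplices met by a geodesic between two points, already present, that have rational barycentric coordinates. By~(c), the union is a countable invariant subcomplex. It is closed and contains the geodesics between the points of a dense subset, so it is convex. Now~\eqref{pt:exact} shows that $G$ acts amenably on a compact space, and $G$ is exact.\qed

\section{Exact groups and various remarks}
For finitely generated groups, exactness is equivalent to Yu's Property~A~\cite{Higson-Roe}. It implies coarse embeddability into Hilbert space, the split injectivity of the Baum--Connes assembly map, and the Novikov conjecture~\cite{Higson}. All of this now holds for the fundamental group of any finite non-positively curved polygonal complex, and for the following groups.

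\begin{example}
A finitely generated Artin group is \emph{two-dimensional} if its spherical standard parabolic subgroups have rank at most two. Charney--Davis~\cite{Charney-Davis} proved that it then acts cocompactly on a \cat\ polygonal complex, namely its modified Deligne complex with the Moussong metric. The vertex stabilisers are trivial, infinite cyclic, or dihedral Artin groups. The latter are central extensions of virtually free groups, hence exact. Therefore \emph{every two-dimensional Artin group is exact}. The groups of hyperbolic type were treated in~\cite{Horbez-Huang}.
\end{example}

\begin{example}
A non-positively curved complex of groups over a finite Euclidean polygonal complex is developable, and its universal development is \cat~\cite[III.$\mathcal C$.4.17]{BH}. Its fundamental group is therefore exact whenever the local groups are. In particular, \emph{every non-spherical triangle of exact groups} in the sense of Gersten--Stallings~\cite{Stallings} \emph{has exact fundamental group}. This extends to dimension two the theorem of Dykema and Tu on graphs of groups~\cite{Dykema,Tu}.
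\end{example}

\begin{rem}
The theorem also covers \cat\ complexes made of finitely many shapes of hyperbolic triangles. Replacing each triangle by the Euclidean one with the same side lengths can only increase the angles, and so preserves the link condition. The theorem can also be iterated. For instance, a group acting factorwise on a finite product of \cat\ polygonal complexes with finitely many shapes is exact as soon as its vertex stabilisers are.
\end{rem}

\begin{rem}\label{rem:higher}
Dimension two was used in two ways. An edge has a single gate, and the transverse spaces are trees whose branch points come from edge paths. The information that $\omega$ carries beyond its limit point is thus attached to a countable set, which makes it Borel. In higher dimensions, transverse spaces depend on continuous parameters and we do not know how to extract this information measurably. We also do not know whether the groups acting properly and cocompactly on \cat\ polygonal complexes have finite asymptotic dimension.
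\end{rem}

\end{document}
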